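\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\calclayout

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\HL}{\mathcal{H}(n,1)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Flat compact Hermite-Lorentz manifolds in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

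\begin{abstract}
We prove that flat compact Hermite-Lorentz manifolds are complete, and we classify them up to finite cover in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge1$ and $\HL=\mathrm U(n,1)\ltimes\C^{n+1}$. A flat Hermite-Lorentz manifold is a manifold modelled on $\C^{n+1}$ with changes of charts in $\HL$. It is complete when it is the quotient of the whole of $\C^{n+1}$ by a discrete group. Flat compact Riemannian manifolds are always complete, and by Bieberbach's theorems they are finitely covered by tori. In the Lorentzian case the corresponding picture was obtained in two independent steps. The complete manifolds were described by Goldman and Kamishima \cite{GK}, Fried \cite{Fried87}, and Grunewald and Margulis \cite{GM}. Carri\`ere \cite{Car} proved that there are no others.

A subgroup of $\HL$ is called crystallographic if its action on $\C^{n+1}$ is properly discontinuous and cocompact. Such a group is virtually polycyclic \cite{GM}. Barucchieri \cite{Bar} showed that it is virtually nilpotent or virtually abelian by cyclic, parametrised the unipotent simply transitive subgroups of $\HL$, and gave a classification up to finite index for $n\le3$. Her classification of the manifolds thus carries two restrictions: they are assumed complete, and their complex dimension is at most $4$. In this article we remove both.

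Completeness is predicted by the conjecture of Markus, according to which a compact affine manifold with parallel volume is complete. Carri\`ere's theorem requires the linear holonomy to contract at most one real direction at a time, whereas $\mathrm U(n,1)$ contracts two. For complex surfaces the answer follows from the classification of affine structures, see \cite{Kli}. In higher dimension Tholozan \cite{Tho} proved completeness for Hermite-Lorentz manifolds that are \emph{Kleinian}, that is, quotients of an open subset of the affine space. Recently Diaf, Galiay and Hanounah \cite{DGH1,DGH2} proved the Kleinian case of the conjecture for linear holonomy in $\mathrm{SO}(2,2)$ or in a semisimple group of real rank one, and for virtually solvable holonomy. We shall make no assumption on the developing map.

Sections \ref{Discs} and \ref{Compl} are devoted to completeness. The argument works over the three real division algebras, so let us fix the following terminology.

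\begin{defi}
Let $\K$ be $\R$, $\C$ or $\mathbb H$, and let $V=\K^m$ with its standard norm, scalars acting on the right. Let $G_\K$ be the group of real linear maps $v\mapsto Avq$ with $A\in\mathrm{GL}(m,\K)$, $q\in\K$, $|q|=1$. Each $L\in G_\K$ has singular values $\sigma_1(L)\ge\dots\ge\sigma_m(L)>0$: there are orthonormal $\K$-bases $(e_j)$, $(f_j)$ such that $Le_j=\sigma_jf_j$ and $L$ is a similarity from $e_j\K$ onto $f_j\K$. A subgroup of $G_\K$ is \emph{unimodular} if $\sigma_1\cdots\sigma_m=1$ on it. It has \emph{$\K$-discompacity at most one} if $m=1$ or if $\sigma_{m-1}$ is bounded below on it by a positive constant.
\end{defi}

\begin{theo}\label{Main}
A compact affine manifold whose linear holonomy lies in a unimodular subgroup of $G_\K$ of $\K$-discompacity at most one is complete.
\end{theo}

For $\K=\R$ this is Carri\`ere's theorem. The elements of $\mathrm U(n,1)$, $\mathrm O(3,\C)$ and $\mathrm{Sp}(n,1)\mathrm{Sp}(1)$ have singular values $\sigma,1,\dots,1,\sigma^{-1}$, whence the following.

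\begin{coro}\label{Cor}
Every flat compact Hermite-Lorentz manifold is complete. The same holds for compact complex threefolds with a flat holomorphic Riemannian metric, and for compact affine manifolds modelled on $\mathbb H^{n+1}$ with linear holonomy in $\mathrm{Sp}(n,1)\mathrm{Sp}(1)$.
\end{coro}

The case of threefolds answers a question of Dumitrescu and Zeghib \cite{DZ}, whose Kleinian case is in \cite{Tho}.

The proof starts from Carri\`ere's degenerating ellipsoids, which were used in the complex setting by Tholozan. We deduce from them a second order condition at the points where geodesics stop. It is a version of the Behnke--Peschl condition \cite{BP} of the theory of lineally convex domains, and it leads to an inequality between the radii of the affine discs of the universal cover. For domains of $\C^m$, related statements are due to Kiselman \cite{Kis} and to Nikolov and Thomas \cite{NT}. The inequality forces an incomplete manifold to be foliated by complete hyperplanes. We exclude this with Fried's half-space argument \cite{Fried80} and the volume argument of Goldman and Hirsch \cite{GH}.

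In Section \ref{Cryst} we turn to the classification and treat the groups that are not virtually nilpotent. They are governed by real and complex Salem numbers.

\begin{defi}
A \emph{Salem unit} is an algebraic integer $\lambda$ with $|\lambda|>1$ which is conjugate to $\lambda^{-1}$ and whose conjugates other than $\lambda^{\pm1},\bar\lambda^{\pm1}$ have modulus $1$. Let $p_\lambda$ be its minimal polynomial if $\lambda\notin\R$, and the square of that polynomial if $\lambda\in\R$. When $\deg p_\lambda\le2n$, let $B_\lambda\in\mathrm{GL}(2n+1,\Z)$ be block diagonal, made of the companion matrices of the irreducible factors of $p_\lambda$ and of an identity block. Put $\Gamma_\lambda=\Z^{2n+1}\rtimes_{B_\lambda}\Z$.
\end{defi}

In Section \ref{Unip} we attach a nilpotent Lie algebra $\g(\delta)$ to a \emph{datum} $\delta=(T,q,\beta,S,\mu,w)$ of linear algebra, and we determine the data, called \emph{admissible}, that come from Hermite-Lorentz geometry. In Section \ref{Latt} we find the rational forms of these algebras and the isomorphisms between them. Calling two groups commensurable when they have isomorphic subgroups of finite index, we obtain the following.

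\begin{theo}\label{Class}
Up to commensurability, the fundamental groups of flat compact Hermite-Lorentz manifolds of complex dimension $n+1$ are exactly the following.
\begin{enumerate}
\item The groups $\Gamma_\lambda$, where $\lambda$ is a Salem unit with $\deg p_\lambda\le2n$. The groups $\Gamma_\lambda$ and $\Gamma_{\lambda'}$ are commensurable if and only if some positive power of $\lambda$ is a positive power of $\lambda'$ or of $\bar\lambda'$.
\item The nilpotent groups with rational Lie algebra $\g(\delta)$, where $\delta$ is an admissible datum over $\Q$ with $3\dim T+\dim S=2n-2$. Two data give commensurable groups if and only if they are equivalent or, when $\dim T=1$ and $\beta\ne0$, related by the change of $T$ described in Proposition \ref{Iso}.
\end{enumerate}
\end{theo}

The equivalence of data is an explicit linear change of coordinates. We do not choose a representative in each class. Finally, in Section \ref{Top}, we translate the result into a classification of the manifolds up to finite cover.

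\section{Discs in affine manifolds of discompacity one}\label{Discs}

In this section and the next, $M$ is a connected manifold as in Theorem \ref{Main}. If $m=1$ it is Riemannian, so we assume $m\ge2$. Let $X$ be its universal cover, $\Gamma$ its fundamental group, $D:X\to V$ the developing map and $L(g)$ the linear holonomy of $g\in\Gamma$. Fix $c>0$ with $\sigma_{m-1}\ge c$ on $L(\Gamma)$. Taking inverses, we also have $\sigma_2\le 1/c$ on $L(\Gamma)$.

For $x\in X$ let $\Omega_x$ be the set of $v\in V$ such that the segment from $D(x)$ to $D(x)+v$ has a lift starting at $x$, and let $\exp_xv$ be the endpoint of this lift. The set $\Omega_x$ is open and star-shaped, $\exp_x$ is continuous on it, and $\Omega_{gx}=L(g)\Omega_x$. We will use two elementary facts.
\begin{itemize}
\item[(E1)] If $C\subseteq\Omega_x$ is convex, $u\in C$ and $x'=\exp_xu$, then $C-u\subseteq\Omega_{x'}$ and $\exp_{x'}(v-u)=\exp_xv$ for $v\in C$.
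\item[(E2)] If $[0,v)\subseteq\Omega_x$ and $v\notin\Omega_x$, then $\exp_x(tv)$ leaves every compact set as $t\to1$.
\end{itemize}
Choose a compact set $X_0$ with $\Gamma X_0=X$, and $\varepsilon>0$ such that the closed ball of radius $\varepsilon$ lies in $\Omega_z$ for all $z\in X_0$. The images of this ball under the maps $\exp_z$, $z\in X_0$, form a compact set $X_1$.

\begin{lemm}\label{Contact}
Let $\Pi\subseteq V$ be a $\K$-subspace of dimension $2$, let $\mathcal W\subseteq\Pi\cap\Omega_x$ be open in $\Pi$, and let $y\in\partial\mathcal W$ satisfy $[0,y)\subseteq\mathcal W$. Suppose that near $y$ we have $\mathcal W=\{\varphi<0\}$, where $\varphi$ is a $C^2$ function on $\Pi$ with $d\varphi(y)\neq0$. Let $\ell$ be the unique $\K$-line in $\ker d\varphi(y)$. If the Hessian of $\varphi$ at $y$ is negative on some vector of $\ell$, then $y\in\Omega_x$.
\end{lemm}

\begin{proof}
Suppose $y\notin\Omega_x$. Take $y_i\in[0,y)$ converging to $y$, and write $x_i=\exp_xy_i=g_iz_i$ with $z_i\in X_0$. By (E2) and the properness of the action, the sets $g_iX_1$ leave every compact set. There is a $\K$-hyperplane on which $L(g_i)^{-1}$ has norm at most $1/c$, and it contains a unit vector $u_i\in\Pi$. Hence
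\begin{equation}\label{escape}
\exp_{x_i}(u_ia)\in g_iX_1\qquad\text{for all }a\in\K,\ |a|\le c\varepsilon .
\end{equation}
We may assume $u_i\to u$.

If $u\K\ne\ell$, choose a unit vector $e=ua$ with $d\varphi(y)e<0$. If $u\K=\ell$, choose a unit vector $e=ua$ on which the Hessian is negative. Put $e_i=u_ia$. In the second case, after passing to a subsequence and possibly changing the sign of $a$, we have $d\varphi(y_i)e_i\le0$ for all $i$.

Near $y$, and in the directions close to $e$, the function $\varphi$ is strictly decreasing in the first case and strictly concave in the second. So in both cases there is $s\in(0,c\varepsilon)$ such that $y+se\in\mathcal W$ and $y_i+[0,s]e_i\subseteq\mathcal W$ for large $i$. By (E1),
\[\exp_{x_i}(se_i)=\exp_x(y_i+se_i)\longrightarrow\exp_x(y+se),\]
which contradicts \eqref{escape}.
\end{proof}

\begin{defi}
Let $\Delta=\{a\in\K\ |\ |a|\le1\}$. For $x\in X$ and $v\in V$ we set
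\[F(x,v)=\inf\{1/R\ |\ R>0,\ Rv\Delta\subseteq\Omega_x\}.\]
\end{defi}

Thus $F(x,v)<1$ if and only if $v\Delta\subseteq\Omega_x$, and $M$ is complete if and only if $F=0$. We have $F(x,va)=|a|F(x,v)$ and
\begin{equation}\label{Finv}
F(gz,v)=F(z,L(g)^{-1}v)\le\varepsilon^{-1}|L(g)^{-1}v|\qquad(z\in X_0,\ g\in\Gamma).
\end{equation}

\begin{lemm}\label{TwoDiscs}
Let $v,w\in V$ be independent over $\K$, and let $0\le t<1$. Suppose that $F(x,v)<1$ and $F(x',w)<1$, where $x'=\exp_x(tv)$. Then $\Omega_{x'}$ contains the points
\[\Phi(\alpha,\beta)=\big((1-t^2)v\alpha+w\beta\big)(1+t\alpha)^{-1},\qquad\alpha,\beta\in\K,\quad|\alpha|+|\beta|<1.\]
\end{lemm}

\begin{proof}
The map $\Phi$ is the restriction of a projective transformation. It is a diffeomorphism from $\{|\alpha|<1\}$ onto an open subset of $\Pi=v\K\oplus w\K$, and it sends affine $\K$-lines into affine $\K$-lines. Fix $p\in(0,1)$ and put $\mathcal W_r=\Phi(\{|\alpha|^p+|\beta|^p<r\})$. As $p$ is arbitrary, it suffices to show that $\overline{\mathcal W_r}\subseteq\Omega_{x'}$ for all $r<1$. This holds for small $r$. If it fails for a first value $r<1$, then $\mathcal W_r\subseteq\Omega_{x'}$ and there is a point $y=\Phi(\alpha_0,\beta_0)\in\partial\mathcal W_r$ outside $\Omega_{x'}$.

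We have $\Phi(0,\beta)=w\beta$, and $\Phi(\alpha,0)=va-tv$ with $a=(\alpha+t)(1+t\alpha)^{-1}\in\Delta$. These points belong to $\Omega_{x'}$ by the hypotheses and (E1). So $\alpha_0$ and $\beta_0$ are both nonzero.

The set $\mathcal W_r\cap y\K$ is, up to a linear identification, the image of $\{|\zeta|<1\}$ under $\zeta\mapsto\zeta(1+t\alpha_0\zeta)^{-1}$. This is a round disc, so $[0,y)\subseteq\mathcal W_r$.

The function $\psi=|\alpha|^p+|\beta|^p-r$ is smooth near $(\alpha_0,\beta_0)$. Its differential at this point is nonzero and vanishes on $e\K$, where $e=(\alpha_0|\alpha_0|^{-p},-\beta_0|\beta_0|^{-p})$. For small real $s$,
\[\psi\big((\alpha_0,\beta_0)+se\big)=|\alpha_0|^p(1+s|\alpha_0|^{-p})^p+|\beta_0|^p(1-s|\beta_0|^{-p})^p-r,\]
which has negative second derivative. Now $\Phi$ sends a neighbourhood of $(\alpha_0,\beta_0)$ in $(\alpha_0,\beta_0)+e\K$ onto a neighbourhood of $y$ in an affine $\K$-line. The restriction of $\varphi=\psi\circ\Phi^{-1}$ to this line has a critical point at $y$. The Hessian at a critical point does not depend on the coordinates, so it has a negative direction. Lemma \ref{Contact} gives $y\in\Omega_{x'}$, a contradiction.
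\end{proof}

\begin{prop}\label{Harnack}
For every $x\in X$ the function $F(x,\cdot)$ is a seminorm. If $F(x,u)<1$, then
\[F(x,w)\le2F(\exp_xu,w)\qquad\text{for all }w\in V.\]
\end{prop}

\begin{proof}
Lemma \ref{TwoDiscs} with $t=0$ gives the triangle inequality for independent vectors. For dependent vectors it follows from homogeneity.

For the second assertion we may assume $u\ne0$ and, by continuity of seminorms, that $w$ is independent of $u$. Write $u=tv$ with $0<t<1$ and $F(x,v)<1$, and put $x'=\exp_xu$. Suppose $F(x',w)<1$. Taking $\alpha=-t$ in Lemma \ref{TwoDiscs}, we see that $\Omega_{x'}$ contains $-u+wb$ whenever $|b|<1/(1+t)$. By (E1) we get $\frac12w\Delta\subseteq\Omega_x$, that is $F(x,w)<2$. We conclude by homogeneity.
\end{proof}

\section{Completeness}\label{Compl}

\subsection{The complete directions}

By Proposition \ref{Harnack}, the $\K$-subspace $N=\{v\ |\ F(x,v)=0\}$ is the same at any two sufficiently close points. So it does not depend on $x$, and it is invariant under $L(\Gamma)$.

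\begin{prop}\label{Hyper}
The subspace $N$ has codimension at most one over $\K$.
\end{prop}

\begin{proof}
Suppose $N\ne V$, and take $x$ and $v$ with $F(x,v)=1$. Multiplying $v$ by a unit scalar, we may assume $v\notin\Omega_x$. Let $t_i$ increase to $1$, write $x_i=\exp_x(t_iv)=g_iz_i$ with $z_i\in X_0$, and put $L_i=L(g_i)$. We have $F(x_i,v)\ge1/(1-t_i)$, so $\sigma_m(L_i)\to0$ by \eqref{Finv}. By unimodularity $\sigma_1(L_i)\to\infty$.

Choose orthonormal bases with $L_ie_{j,i}=\sigma_j(L_i)f_{j,i}$, and assume $f_{j,i}\to f_j$. By Proposition \ref{Harnack} and \eqref{Finv},
\[F(x,f_{1,i})\le2F(x_i,f_{1,i})\le\frac{2}{\varepsilon\sigma_1(L_i)}\longrightarrow0 .\]
Hence $f_1\in N$.

Now fix $g\in\Gamma$. Since $\sigma_2(L(g)L_i)\le1/c$, there is a $\K$-line $\ell_i$ such that $\dist(L(g)L_iu,\ell_i)\le|u|/c$ for all $u$. Taking $u=e_{j,i}$ we find
\[\dist(L(g)f_{j,i},\ell_i)\le\frac1{c\,\sigma_j(L_i)}.\]
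For $j=1$ this shows that $\ell_i$ converges to the line spanned by $L(g)f_1$, which lies in $N$. For $j\le m-1$ it then gives $\dist(L(g)f_j,N)\le c^{-2}$. As $F(z,\cdot)$ is a seminorm vanishing on $N$, we get
\[F(g^{-1}z,f_j)=F(z,L(g)f_j)\le\varepsilon^{-1}c^{-2}\qquad(z\in X_0,\ j\le m-1).\]
So $F(\cdot,f_j)$ is bounded on $X$. Every geodesic with direction in $f_j\K$ can therefore be extended by a fixed length from any of its points, and is complete. Thus $f_1,\dots,f_{m-1}\in N$.
\end{proof}

\subsection{The transverse similarity structure}

Assume from now on that $M$ is not complete, so that $N$ is a hyperplane. Let $E=V/N$ with its Euclidean structure, let $\mathrm{pr}:V\to E$ be the projection, and put $\bar D=\mathrm{pr}\circ D$. Since $E$ has dimension one over $\K$, every $g\in\Gamma$ induces a similarity $\bar g$ of $E$.

The constant vector fields of $N$ are complete and commute, so $N$ acts on $X$ by lifts of translations. It follows that $\Omega_x+N=\Omega_x$. Put $O_x=\bar D(x)+\mathrm{pr}(\Omega_x)$. Then $O_{gx}=\bar gO_x$, and (E1) implies:
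\begin{itemize}
\item[(E3)] If $C\subseteq O_x$ is convex and $x'=\exp_xu$ satisfies $\bar D(x')\in C$, then $C\subseteq O_{x'}$.
\end{itemize}
Let $B_x$ be the largest open ball centred at $\bar D(x)$ and contained in $O_x$. Its radius $r(x)$ is finite, and it is continuous in $x$ by (E3). Some point of $\partial B_x$ lies outside $O_x$. The next lemma adapts an argument of Fried \cite{Fried80}.

\begin{lemm}\label{Half}
If $y\in\partial B_x\setminus O_x$, then $O_x$ contains the half-space
\[H_x=\{p\in E\ |\ \langle p-y,\bar D(x)-y\rangle>0\}.\]
\end{lemm}

\begin{proof}
Let $e$ be the inner unit normal of $B_x$ at $y$. Along a geodesic from $x$ lying over the radius that ends at $y$, take points $x_i$ with $\bar D(x_i)=y+t_ie$ and $t_i\to0$. Then $B_x\subseteq O_{x_i}$ and $y\notin O_{x_i}$, so $r(x_i)=t_i$. Write $x_i=g_iz_i$ with $z_i\in X_0$. We may assume that $z_i\to z$ and that the orthogonal parts $k_i$ of $\bar g_i$ converge to some $k$. The ratio of $\bar g_i$ is $t_i/r(z_i)$, which tends to $0$.

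The balls $\bar g_i^{-1}B_x\subseteq O_{z_i}$ converge to the half-space
\[H'=\{p\ |\ \langle p-\bar D(z),k^{-1}e\rangle>-r(z)\},\]
in the sense that they eventually contain each compact subset of $H'$. By (E3) they lie in $O_z$ for large $i$, so $H'\subseteq O_z$. By (E3) again $H'\subseteq O_{z_i}$ for large $i$, that is $\bar g_iH'\subseteq O_{x_i}$.

The half-space $\bar g_iH'$ has inner normal $k_ik^{-1}e$, which tends to $e$, and its boundary is at distance $O(t_i)$ from $y$. So these half-spaces converge to $H_x$. In particular they eventually contain $\bar D(x)$, and then they lie in $O_x$ by (E3). Hence $H_x\subseteq O_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Since $H_x$ contains $\overline{B_x}\setminus\{y\}$, the point $y$ of Lemma \ref{Half} is unique. Call it $\pi(x)$. The map $\pi:X\to E$ satisfies $\pi(gx)=\bar g\pi(x)$. It is constant along the orbits of $N$, and along a geodesic from $x$ lying over the radius that ends at $\pi(x)$.

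If $x$ and $x'$ are close, then $H_x\subseteq O_{x'}$ by (E3), so $\pi(x')\notin H_x$. In other words
\[\langle\pi(x')-\pi(x),\bar D(x)-\pi(x)\rangle\le0 .\]
Adding the inequality obtained by exchanging $x$ and $x'$, we get
\[|\pi(x')-\pi(x)|^2\le\langle\pi(x')-\pi(x),\bar D(x')-\bar D(x)\rangle .\]
So $\pi$ is locally Lipschitz. Wherever it is differentiable, its differential vanishes on $N$ and on one more real direction, hence is not onto $E$.

Choose a smooth complement in $TM$ to the parallel subbundle defined by $N$. Let $Y(x)\in V$ be the vector of this complement with $\mathrm{pr}\,Y(x)=\pi(x)-\bar D(x)$. Then $Y$ descends to a Lipschitz vector field on $M$. As $\mathrm{pr}\circ(D+Y)=\pi$, we have $\det(\mathrm{Id}+\nabla Y)=0$ almost everywhere.

Passing to a double cover if necessary, the volume form of $V$ defines a parallel volume form $\vol$ on $M$. For any smooth vector field $Y'$ on $M$, the maps $D+tY':X\to V$ form a homotopy of equivariant maps. So the pull-backs of the volume form descend to cohomologous forms on $M$, and
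\[\int_M\det(\mathrm{Id}+\nabla Y')\,\vol=\int_M\vol\neq0 .\]
Approximating $Y$ by smooth fields in the Sobolev space $W^{1,d}$, with $d=\dim_\R M$, we obtain the same identity for $Y$. This is a contradiction.
\end{proof}

\section{Crystallographic groups of Hermite-Lorentz motions}\label{Cryst}

By Corollary \ref{Cor} it remains to classify the crystallographic subgroups of $\HL$. Write $V=\C\times W\times\C$ with $W=\C^{n-1}$, so that the Hermitian form $h$, linear in its first variable, takes the value $r\bar s+s\bar r+|u|^2$ on $(r,u,s)$. We use the following description.

\begin{prop}[{\cite[Proposition 2.5]{Bar}}]\label{Param}
Up to conjugation, the Lie algebras of the unipotent simply transitive subgroups of $\HL$ are exactly the following. The element with translation part $(r,u,s)$ has linear part
\[(r',u',s')\mapsto(-h(u',\gamma)+ibs',\ s'\gamma,\ 0),\]
where $\gamma=\gamma_2(u)+\gamma_3(s)\in W$ and $b=b_2(u)+b_3(s)\in\R$ are $\R$-linear in $(u,s)$. Writing $\gamma',b'$ for their values at $(u',s')$, they are subject to
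\begin{equation}\label{constr}
\gamma_2(s'\gamma-s\gamma')=0,\qquad b_2(s'\gamma-s\gamma')=2\Im h(\gamma,\gamma').
\end{equation}
\end{prop}

In these coordinates the bracket is
\begin{equation}\label{bracket}
[(r,u,s),(r',u',s')]=\big(h(u,\gamma')-h(u',\gamma)+i(bs'-b's),\ s'\gamma-s\gamma',\ 0\big).
\end{equation}
The next statement makes the dichotomy of \cite[Theorem 1.6]{Bar} more precise.

\begin{prop}\label{Dicho}
A crystallographic group $\Gamma\le\HL$ either has a subgroup of finite index which is a lattice in a unipotent simply transitive subgroup of $\HL$, or is commensurable with some $\Gamma_\lambda$.
\end{prop}

\begin{proof}
By \cite{GM} we may assume that $\Gamma$ is torsion free and polycyclic, and that its Zariski closure $G\le\HL$ is Zariski connected and solvable. The unipotent radical $U$ of $G$ acts simply transitively on $V$, see \cite[Theorem 1.4 and Corollary 1.5]{FG} and \cite[Theorem III.1]{Aus}. So $G=U\rtimes R$, where the stabiliser $R$ of the origin is an algebraic torus. The translation part is an $R$-equivariant isomorphism from the Lie algebra $\mathfrak u$ of $U$ onto $V$. Hence for $g=u\rho\in\Gamma$ the real linear maps $L(g)$, $\rho$ and $\mathrm{Ad}(g)|_{\mathfrak u}$ have the same characteristic polynomial.

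The group $\Gamma\cap U$ is a lattice in its Zariski closure $U_0$, and $U_0$ contains $[G,G]$. So $\mathrm{Ad}(g)$ preserves a lattice of $\mathfrak u_0$ \cite[Chapter II]{Rag} and is trivial on $\mathfrak u/\mathfrak u_0$. Its characteristic polynomial is therefore integral, with constant term $\pm1$.

If all eigenvalues of all elements of $\Gamma$ have modulus $1$, they are roots of unity by Kronecker's theorem. The image of $\Gamma$ in $R$ is then finite, hence trivial by connectedness, and $\Gamma$ is a lattice in $U$.

Otherwise some $\rho\in R$ has an eigenvalue off the unit circle. We claim that $U$ consists of translations. If not, $L(U)$ fixes a unique null line, which is $\{u=s=0\}$ in Proposition \ref{Param}. Then $\rho$ acts on this line by a scalar of modulus $\kappa\ne1$. Its eigenvalues on the coordinates $(u,s)$ have moduli $1$ and $\kappa^{-1}$, and on the entries $(\gamma,b)$ they have moduli $\kappa$ and $\kappa^2$. So the equivariant map $(u,s)\mapsto(\gamma,b)$ is zero, which proves the claim.

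Thus $L(\Gamma)\subseteq R$ acts on the expanding line of $\rho$ through a character $\lambda$. The eigenvalues of the real map $L(g)$ are $\lambda(g)^{\pm1}$, $\overline{\lambda(g)}{}^{\pm1}$ and numbers of modulus $1$. Only finitely many monic integral polynomials of given degree have roots in a given disc. So $|\lambda|$ has infinite cyclic image, and by Kronecker's theorem it has finite kernel in $L(\Gamma)$. Passing to finite index we get $\Gamma=\Lambda\rtimes\langle g\rangle$, where $\Lambda$ consists of translations. It has rank $2n+1$, since $\Gamma$ has cohomological dimension $2n+2$.

The element $g$ acts on $\Lambda$ by a semisimple matrix $B$, whose eigenvalues off the unit circle are $\lambda^{\pm1},\bar\lambda^{\pm1}$, counted with multiplicity. Replacing $g$ by a nonzero power, we may assume that $|\lambda|>1$ and that $1$ is the only root of unity among the eigenvalues. By Kronecker's theorem, every irreducible factor of the characteristic polynomial other than $x-1$ has roots both outside and inside the unit circle. So $\lambda$ is a Salem unit, and the characteristic polynomial is $p_\lambda$ times a power of $x-1$. As $\deg p_\lambda$ is even, it is at most $2n$. Finally $B$ and $B_\lambda$ are conjugate over $\Q$, so $\Gamma$ is commensurable with $\Gamma_\lambda$.
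\end{proof}

\begin{prop}\label{Salem}
Every $\Gamma_\lambda$ is isomorphic to a crystallographic subgroup of $\HL$. The groups $\Gamma_\lambda$ and $\Gamma_{\lambda'}$ are commensurable if and only if $\lambda^j\in\{\lambda'^l,\bar\lambda'^l\}$ for some $j,l\ge1$.
\end{prop}

\begin{proof}
The semisimple matrix $B_\lambda\oplus1$ has eigenvalues $\lambda^{\pm1},\bar\lambda^{\pm1}$ and $n-1$ pairs $\zeta,\bar\zeta$ of modulus $1$. So it is conjugate over $\R$ to an element $\mathrm{diag}(\bar\lambda,\zeta_1,\dots,\zeta_{n-1},\lambda^{-1})$ of $\mathrm U(n,1)$. The translations by $\Z^{2n+1}\times\{0\}$ and the map $v\mapsto(B_\lambda\oplus1)v+e_{2n+2}$ generate a copy of $\Gamma_\lambda$. It acts freely and properly, and the quotient is the mapping torus of $B_\lambda$.

The largest nilpotent normal subgroup of a finite index subgroup of $\Gamma_\lambda$ is its intersection with $\Z^{2n+1}$. So commensurability means that $B_\lambda^j$ is conjugate over $\Q$ to $B_{\lambda'}^{\pm l}$ for some $j,l\ge1$. These matrices are semisimple, and the characteristic polynomial of $B_\lambda^{\pm j}$ is $p_{\lambda^j}$ times a power of $x-1$. The criterion follows.
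\end{proof}

\section{Unipotent simply transitive groups in every dimension}\label{Unip}

\subsection{The Lie algebras $\g(\delta)$}

Let $\F$ be $\Q$ or $\R$. Let $A=\F^2$ with its determinant form, and let $Z$ be a second copy of $A$, with identification $a\mapsto\hat a$.

\begin{defi}
A \emph{datum} $\delta=(T,q,\beta,S,\mu,w)$ over $\F$ consists of
\begin{itemize}
\item a vector space $T$, of dimension $k\ge0$, with a positive definite symmetric bilinear form $q$;
\item symmetric bilinear maps $\beta_t:A\times A\to A$, depending linearly on $t\in T$;
\item a vector space $S$ and endomorphisms $\mu_y$ of $A$, depending linearly on $y\in S$;
\item a vector $w\in S\cup Z$.
\end{itemize}
The Lie algebra $\g(\delta)$ is $T\oplus A\oplus S\oplus(T\otimes A)\oplus Z$, with nonzero brackets
\[[t,a]=t\otimes a,\qquad[a,a']=\det(a,a')\,w,\qquad[a,y]=\widehat{\mu_ya},\]
\[[t',t\otimes a]=q(t',t)\,\hat a,\qquad[a',t\otimes a]=\widehat{\beta_t(a',a)}.\]
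Two data are \emph{equivalent} if some isomorphism between their Lie algebras respects the five summands.
\end{defi}

The Jacobi identity amounts to the symmetry of $q$ and $\beta$. Concretely, an equivalence changes bases in $T$, $A$, $S$ and rescales the identification of $Z$ with $A$. When $k=0$ this identification can be changed arbitrarily.

For a real datum with $A=\C$ and $\det(1,i)=1$ we write
\[\mu_y(a)=f(y)\bar a+(\tau(y)+i\iota(y))a,\]
with $f$ complex valued and $\tau,\iota$ real valued. We let $d$ be the real rank of $(f,\tau):S\to\C\times\R$. For an $\R$-linear map $P:T\to\C$ we consider the condition
\begin{equation}\label{beta}
\beta_t(a,a')=(a\bar a'+\bar aa')P(t)-aa'\overline{P(t)},
\end{equation}
and we put $\|P\|^2=\sum_j|P(t_j)|^2$ for a $q$-orthonormal basis $(t_j)$.

\begin{rema}\label{Cubic}
Under \eqref{beta} the maps $\beta_t(a,\cdot)$ are traceless, and $\det(a,\beta_t(a,a))=3|a|^2\Im(\bar aP(t))$. A symmetric map with this trace property is determined by its cubic form. So $\beta$ can be put in the form \eqref{beta} exactly when it has the trace property and its cubic forms are divisible by a common positive definite quadratic form.
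\end{rema}

\begin{defi}
Let $\mathcal M=\mu(S)$. A datum is \emph{admissible} if it is of one of the following types.
\begin{itemize}
\item[(A)] $w\in Z$ and $\beta=0$. Moreover either $\mu=0$, or $w=0$ and $\mathcal M$ is spanned by one invertible map, which for $k\ge1$ has trace zero and positive determinant.
\item[(B)] $w\notin Z$ and $k=0$. Moreover either $\dim\mathcal M\ge3$, or $\dim\mathcal M=2$, $\mu_w\ne0$ and the images of the elements of $\mathcal M$ span $A$.
\item[(C)] $w\notin Z$, $k\ge1$ and $\tr\mu_w=0$. Moreover the datum is equivalent over $\R$ to one satisfying \eqref{beta} and at least one of
\begin{itemize}
\item[(C1)] $k+d\ge3$;
\item[(C2)] $k=1$ and $f(w)\ne0$;
\item[(C3)] $f=0$ and $\iota(w)>-2\|P\|^2$.
\end{itemize}
\end{itemize}
\end{defi}

Notice that (C1) is automatic for $k\ge3$. Admissibility is preserved by equivalence, and a rational datum is admissible if and only if it is so over $\R$.

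\subsection{Reduction and realisation}

\begin{lemm}\label{Model}
Up to isomorphism, the Lie algebras of Proposition \ref{Param} are the $\g(\delta)$ for the following real data. We have $A=\C$, and $\beta$ is given by \eqref{beta} for some $P$. The space $S$ is a real subspace of codimension $k$ in a Hermitian space $W_1$ of complex dimension $n-1-k$. There are $v\in S$ and $p_1\in W_1$ with
\begin{equation}\label{model}
f=h(\cdot,p_1),\qquad\tau=-\tfrac12\Im h(\cdot,v),\qquad\iota(v)=|v|^2-2|p_1|^2-2\|P\|^2,
\end{equation}
the form $\iota$ being otherwise arbitrary. Finally $w=v$ if $v\ne0$, and $w\in Z$ is arbitrary if $v=0$.
\end{lemm}

\begin{proof}
Let $I$ be the image of $\gamma_2$, and write $\gamma_3(s)=sp-\frac i2\bar sv$, so that $v=i\gamma_3(1)-\gamma_3(i)$. The equations \eqref{constr} say that $h$ is real on $I$, that $\ker\gamma_2$ contains $\C I$ and $v$, and that
\begin{equation}\label{b2}
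b_2(s\gamma_2u)=2\Im h(\gamma_2u,\gamma_3s),\qquad b_2(v)=\tfrac12|v|^2-2|p|^2 .
\end{equation}
Let $W_1=(\C I)^\perp$ and $S=W_1\cap\ker\gamma_2$, and let $T$ be a real complement of $S$ in $W_1$. Then $\gamma_2:T\to I$ is an isomorphism. Put $q(t,t')=h(\gamma_2t,\gamma_2t')$.

We take $A=\{(0,\phi(a),a)\ |\ a\in\C\}$, where $\phi:\C\to T$ is $\R$-linear. This replaces $\gamma_3$ by $\gamma_3+\gamma_2\phi$, for which \eqref{b2} still holds, and it changes $v$ by an arbitrary element of $\C I$. So we can arrange that $v\in S$.

Put $\hat a=(-a,0,0)$ and $t\otimes a=[t,a]$, which equals $(0,a\gamma_2t,0)$ modulo $Z$. By \eqref{bracket}, $T$ and $\ker\gamma_2\oplus Z$ are abelian. For $y\in\ker\gamma_2$, the brackets $[t,y]$ and $[a,y]$ are the elements of $Z$ corresponding to
\[h(y,\gamma_2t)\qquad\text{and}\qquad h(y,\gamma_3a)+ib_2(y)a .\]
For $y=a'\gamma_2t'$ these give the form $q$ and, using \eqref{b2}, formula \eqref{beta} with $P(t)=h(\gamma_2t,p)$. For $y\in S$ they give $[t,y]=0$ and \eqref{model}. Here $p_1$ is the component of $p$ in $W_1$, $\iota=b_2+\frac12\Re h(\cdot,v)$, and $|p|^2=|p_1|^2+\|P\|^2$.

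The bracket of $1,i\in A$ is $v$ plus an element of $Z$, which can be prescribed through $b_3$. If $v\ne0$, we replace $S$ by the graph of a linear map $S\to Z$ containing this bracket.

Conversely, given the objects of the statement, let $T$ be a complement of $S$ in $W_1$ and let $W=\C^k\oplus W_1$. Define $\gamma_2$ to be an isometry from $(T,q)$ onto $I=\R^k$, extended by zero on $\C^k\oplus S$. The formulas above define $p$, $\gamma_3$ and $b_2$, and \eqref{b2} holds.
\end{proof}

\begin{prop}\label{Real}
Up to isomorphism, the Lie algebras of the unipotent simply transitive subgroups of $\HL$ are exactly the $\g(\delta)$, where $\delta$ is an admissible real datum with $3k+\dim S=2n-2$.
\end{prop}

\begin{proof}
We compare the admissible data with those of Lemma \ref{Model}. If $v=0$, then \eqref{model} forces $p_1=0$ and $P=0$, and $\mu_y$ is multiplication by $i\iota(y)$. If $\iota\neq0$, adding elements of $S$ to the basis of $A$ makes $w=0$. We obtain exactly type (A).

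Assume now $w=v\ne0$. Then $\tr\mu_w=2\tau(w)=0$. If $w$ and $p_1$ are independent over $\C$, the map $(h(\cdot,w),h(\cdot,p_1))$ from $W_1$ to $\C^2$ is onto. Its rank on $S$ is at least $4-k$, so $k+d\ge3$.

Conversely, consider a datum satisfying \eqref{beta}, $\tau(w)=0$ and $k+d\ge3$, where $k=0$ is allowed. Since $k+\dim S$ is even, it is at least $4$. Choose $\xi,\eta>0$ with
\[\xi-2\eta=\iota(w)+2\|P\|^2,\qquad\xi\eta>|f(w)|^2,\]
which is possible for large $\xi$. Choose a real linear form $\nu$ on $S$ with $\nu(w)=\xi$, such that $(\nu,\tau,f)$ has rank $\min(d+1,\dim S)\ge4-k$. Then $(\nu-2i\tau,f)$ extends to a surjection $\Psi$ from $W_1=S\oplus\R^k$ onto $\C^2$. On a complement of $\ker\Psi$ containing $w$ there are a Hermitian structure and a vector $p_1$ with
\[|w|^2=\xi,\qquad h(w,p_1)=f(w),\qquad|p_1|^2=\eta,\qquad\Psi=(h(\cdot,w),h(\cdot,p_1)).\]
We give the even dimensional space $\ker\Psi$ any Hermitian structure and make the sum orthogonal. Then \eqref{model} holds.

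It remains to examine $p_1=cw$ with $c\in\C$. Let first $k\ge1$. If $c=0$ we get (C3). If $c\ne0$ then $f(w)\ne0$, and we get (C2) or (C1).

Conversely, under (C3) choose $\nu$ with $\nu(w)=\iota(w)+2\|P\|^2$. Extend $\nu-2i\tau$ to a surjection $W_1\to\C$, write it as $h(\cdot,w)$ as above, and take $p_1=0$. If (C2) holds and (C1) fails, then $d=1$, so $\tau=0$ and $f$ is a complex multiple of a real form. Choose $\xi>0$ with $\xi-2|f(w)|^2/\xi=\iota(w)+2\|P\|^2$, and write $f=\bar c\nu$ with $\nu$ real and $\nu(w)=\xi$. Extend $\nu$ in the same way and take $p_1=cw$. This settles type (C).

Let now $k=0$. The independent case gives $\dim\mathcal M\ge3$. Conversely, if $\dim\mathcal M\ge3$, we can identify $Z$ with $A$ so that $\tr\mu_w=0$ and $\mathcal M\ne\mathfrak{sl}(A)$. We can then choose a complex structure on $A$ with $\mathcal M+\R i=\mathrm{End}(A)$. So $d=3$, and the datum is realised by the construction above.

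If $p_1=cw$, put $\kappa=|c|^2$. Up to the factor $|w|^2$, the maps $\mu_w$ and $\mu_{iw}$ are
\[m(a)=\bar c\bar a+i(1-2\kappa)a,\qquad m'(a)=i\bar c\bar a+(-\tfrac12+ib)a,\]
where $b\in\R$ is arbitrary. We have $m\ne0$ and $\tr m=0\ne\tr m'$, so $\dim\mathcal M\ge2$. If both had their image in a line $e^{i\theta}\R$, we would have $i(1-2\kappa)=e^{2i\theta}c$ and $-\frac12+ib=-ie^{2i\theta}c$. This gives $\kappa=\frac34$ and $|c|=\frac12$, which is absurd. So the datum is of type (B).

Finally, a datum of type (B) with $\dim\mathcal M=2$ is determined by $\dim S$ and by the pair $(\mathcal M,\mu_w)$, up to left and right multiplication by invertible matrices. Row and column operations leave six possibilities. Either $\mu_w=\mathrm{Id}$, and the second generator of $\mathcal M$ is traceless with positive, zero or negative determinant. Or $\mu_w=E_{11}$, and the second generator is $E_{22}$, $E_{12}+E_{21}$ or $E_{21}$. In the first three cases the Gram determinant of the quadratic form $\det|_{\mathcal M}$ is positive, zero or negative. In the last three this form has rank $2$, $1$ or $0$.

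For the maps above, $\det m=(4\kappa-1)(\kappa-1)$, $\det m'=\frac14-\kappa+b^2$, and the polar form takes the value $(1-2\kappa)b$ on $(m,m')$. For $\kappa=\frac12$ the Gram determinant is $\frac18-\frac12b^2$, which gives the first three cases. The values $(\kappa,b)=(1,1),(1,0),(\frac14,0)$ give the last three. Taking $\iota=0$ on $w^\perp$, we realise all of them.
\end{proof}

\section{Rational forms and isomorphisms}\label{Latt}

Let $\g=\g(\delta)$, and suppose first that $k\ge1$. Then $Z=[\g,[\g,\g]]$. The abelian ideal
\[\mathfrak y=S\oplus(T\otimes A)\oplus Z=\{x\ |\ [x,\g]\subseteq Z\}\]
and the quotient $E=\g/\mathfrak y=T\oplus A$ are intrinsic.

\begin{lemm}\label{Rebuild}
An admissible datum with $k\ge1$ is determined up to equivalence by $\g$ and the subspace $T\subseteq E$. If $T$ is rational for a $\Q$-form of a real algebra $\g(\delta)$, this form is $\g(\delta_0)$ for a rational datum $\delta_0$ equivalent to $\delta$ over $\R$.
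\end{lemm}

\begin{proof}
The space $S\oplus Z$ is the centraliser of $T$ in $\mathfrak y$, and $A$ is the only complement of $T$ in $E$ with $[A,A]\subseteq S\oplus Z$. The brackets then determine the identification of $Z$ with $A$ up to a scalar, and with it $q$, $\beta$, $\mu$ and the class of $w$ modulo $Z$.

To recover a decomposition of $\g$, lift $T$ to an abelian subalgebra and lift $A$, requiring $w=0$ in type (A) with $\mu\neq0$. Then take $T\otimes A=[T,A]$, and choose a complement $S$ of $Z$ in $S\oplus Z$, containing $w$ if $w\notin Z$. In type (A) with $\mu=0$ we have $[A,\mathfrak y]=0$, so $w$ does not depend on the lift. All these choices are solutions of linear equations, so they can be made over $\Q$ when $T$ is rational.
\end{proof}

When $k=1$ and $w\notin Z$, the line $T$ need not be intrinsic. Fix a volume form on the $3$-dimensional space $E$. For $\zeta\in Z^*$ define $M_\zeta\in\mathrm{End}(E)$ by
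\[\zeta([x,[x',x'']])=\vol(M_\zeta x,x',x'').\]
Let $\Theta$ be the commutator of the two endomorphisms attached to a basis of $Z^*$. It is intrinsic up to a scalar.

Call a line $T'=\F t'$ \emph{regular} if $A'=\{M_\zeta t'\ |\ \zeta\in Z^*\}$ is a complement to it. In that case $[t',[A',A']]=0$, and $a\mapsto[t',[t',a]]$ is an isomorphism from $A'$ onto $Z$. So the procedure of Lemma \ref{Rebuild} gives a datum $\delta_{T'}$ with Lie algebra $\g$. We call this a \emph{change of $T$}.

To compute, normalise $q(t,t)=1$ and $\vol(t,a,a')=\det(a,a')$. For $c\in A$ let $M_c$ correspond to $\zeta(\hat a)=\det(a,c)$. Then
\begin{equation}\label{Mc}
M_ct=c,\qquad M_ca=B_ca-\det(c,\mu_wa)\,t,\qquad\text{where }\det(B_ca,a')=\det(c,\beta_t(a,a')).
\end{equation}
In particular $T$ is regular. For $\det(c,c')=1$ we get
\[\Theta t=B_cc'-B_{c'}c-(\tr\mu_w)t,\qquad\det(B_cc'-B_{c'}c,a)=\tr\beta_t(a,\cdot).\]
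So $\Theta t=0$ if and only if $\mu_w$ and all the $\beta_t(a,\cdot)$ are traceless, and then $B_c=-\beta_t(c,\cdot)$. The same criterion applies to every $\delta_{T'}$.

\begin{prop}\label{Iso}
Two admissible data $\delta,\delta'$ over $\F$ have isomorphic Lie algebras if and only if either they are equivalent, or both have $k=1$ and $\beta\neq0$ and $\delta'$ is equivalent to $\delta_{T'}$ for a regular line $T'\subseteq\ker\Theta$. Moreover, if $\delta$ is an admissible real datum, every $\Q$-form of $\g(\delta)$ is isomorphic to $\g(\delta_0)$ for an admissible rational datum $\delta_0$.
\end{prop}

\begin{proof}
The integer $k$ is an invariant. Indeed, when $[\g,[\g,\g]]$ has dimension $2$, the $x$ with $[x,\g]\subseteq[\g,[\g,\g]]$ form a subspace of codimension $k+2$, and otherwise $k=0$. We will use that a subspace which has an intrinsic characterisation in $\g\otimes\C$ is invariant under $\mathrm{Aut}(\C/\Q)$, hence rational for every $\Q$-form.

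\emph{The case $k\ge2$.} We claim that $T$ is the only $k$-dimensional subspace $T'\subseteq E$ with $[T',T']\subseteq Z$ and $[T',[T',\g]]\ne0$. Suppose that $t+a\in T'$ with $a\ne0$, and let $t'+a'\in T'$ be independent of it. Then $t\otimes a'=t'\otimes a$ and $\det(a,a')w\in Z$. The first equation forces $a,a'$ to be independent and $t=t'=0$. So $T'=A$ and $w\in Z$. But then $\beta=0$ and $[A,[A,\g]]=0$. This proves the claim, also over $\C$, and Lemma \ref{Rebuild} gives both assertions.

\emph{The case $k=1$, $\beta=0$.} Normalise $q(t,t)=1$. Suppose first that $[A,w]=0$. Then $A\subseteq E$ is the centraliser of $[\g,\g]$, so it is intrinsic. For $a_0\in A$, the map
\[t\mapsto t+a_0,\qquad t\otimes a\mapsto t\otimes a+\det(a_0,a)w,\qquad y\mapsto y-t\otimes\mu_ya_0,\]
extended by the identity on $A$ and $Z$, is an automorphism. So all complements of $A$ give equivalent data, and we can choose a rational one.

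Suppose next that $w\notin Z$ and $\mu_w\ne0$. By \eqref{Mc} we have $\ker\Theta=T\oplus\ker\mu_w$. A regular line of $\ker\Theta$ other than $T$ is spanned by $t+a_0$ with $0\ne a_0\in\ker\mu_w$. Its datum has $\beta(a',a)=\det(a_0,a)\mu_wa'$. As $\mu_w$ is then nilpotent, the associated cubic is nonzero with a triple root, so this datum is not admissible by Remark \ref{Cubic}. Thus $T$ is the only line giving an admissible datum. It is also the only regular line of $\ker\Theta$ with $\beta=0$ over $\C$, so it is rational.

\emph{The case $k=1$, $\beta\ne0$.} The first assertion follows from Lemma \ref{Rebuild}, the criterion after \eqref{Mc} and the previous case. For the second, notice that $\ker\Theta$ is rational. Suppose that $\delta$ satisfies (C1) or (C2), and let $T'\subseteq\ker\Theta$ be a rational line close to $T$. It is regular, and $\delta_{T'}$ satisfies the trace conditions. Its cubic still has two nonreal roots, so by Remark \ref{Cubic} it can be put in the form \eqref{beta}, continuously in $T'$. The conditions $d\ge2$ and $f(w)\ne0$ are open. Hence $\delta_{T'}$ is admissible, and Lemma \ref{Rebuild} applies to it.

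If $\delta$ satisfies (C3), write $P=P(t)$ and $\iota=\iota(w)$. From \eqref{beta} and \eqref{Mc}, with $\Theta=[M_1,M_i]$, we compute
\[\Theta(P)=(\iota+2|P|^2)\,iP,\qquad\Theta(iP)=(6|P|^2-\iota)P+4\iota|P|^2t .\]
These vectors are independent because $\iota>-2|P|^2$. So $T=\ker\Theta$ is rational.

\emph{The case $k=0$.} In type (A) there are three data up to equivalence, with $[\g,\g]$ of dimension $0$, $1$ or $2$. The algebra is $2$-step nilpotent or abelian, and its centre has codimension $0$, $2$ or $3$ respectively. Every bivector in dimension at most $3$ is decomposable, so each of the three algebras has a single $\Q$-form.

In type (B), $[\g,\g]=\F w\oplus Z$ has dimension $3$. The abelian ideal $\mathfrak a=S\oplus Z$ determines the datum: we have $Z=[\g,\mathfrak a]$, and any complement of $\mathfrak a$ can serve as $A$. So it suffices to characterise $\mathfrak a$. If $\mu_w\ne0$, then $Z$ is the intersection of $[\g,\g]$ with the centre, and $\mathfrak a=\{x\ |\ [x,\g]\subseteq Z\}$.

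If $\mu_w=0$, then $\dim\mathcal M\ge3$, and we claim that $\mathfrak a$ is the only abelian subspace of codimension $2$ with $\dim[\g,\mathfrak a]=2$. Let $\mathfrak a'$ be another one. It contains some $x\in a+\mathfrak a$ with $0\ne a\in A$. The centraliser of $x$ has codimension $1+\dim\mathcal Ma$, and $\mathcal Ma\neq0$. So $\dim\mathcal Ma=1$ and $\mathfrak a'$ is this centraliser. Then $\mathcal M$ contains every map vanishing on $a$, and $\mathfrak a'$ contains every $y\in S$ with $\mu_ya=0$. Hence $[\g,\mathfrak a']$ contains $Z$. It also contains an element of $w+Z$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Class}]
By Corollary \ref{Cor}, the groups in question are the torsion free crystallographic subgroups of $\HL$. Propositions \ref{Dicho} and \ref{Salem} give the first family. They also show that the remaining groups are, up to finite index, the lattices in unipotent simply transitive subgroups. By Malcev's theory \cite[Chapter II]{Rag}, commensurability classes of lattices in a simply connected nilpotent Lie group correspond bijectively to isomorphism classes of $\Q$-forms of its Lie algebra. We conclude with Propositions \ref{Real} and \ref{Iso}.
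\end{proof}

\begin{rema}
In an admissible datum the kernel of $t\mapsto\beta_t$ has codimension at most $2$. Also, $S$ has a subspace of codimension at most $5$ which splits off from $\g(\delta)$ as an abelian factor. So a commensurability class is described by a positive definite rational quadratic form and by a number of further parameters that is bounded independently of $n$.
\end{rema}

\begin{rema}
For $n=3$ we have $k\le1$ and we meet the families of \cite[Appendix A]{Bar}, but the two descriptions do not agree at every entry. For example, the algebra called $\g(0,0,0,0)$ there has $k=1$, $w\notin Z$ and $\beta=\mu=0$. This datum is not admissible, and the proof of Proposition \ref{Iso} shows that every other datum for this algebra is equivalent to it. So this algebra does not occur.
\end{rema}

\section{Topological considerations}\label{Top}

We end with the consequence for the manifolds themselves.

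\begin{coro}
A flat compact Hermite-Lorentz manifold of complex dimension $n+1$ is finitely covered either by a nilmanifold of step at most $3$, or by a bundle over the circle with fibre a real torus of dimension $2n+1$. Two such manifolds have diffeomorphic finite covers if and only if their fundamental groups lie in the same class of Theorem \ref{Class}.
\end{coro}

\begin{proof}
By Corollary \ref{Cor} and the proof of Proposition \ref{Dicho}, a finite cover is either the quotient of a unipotent simply transitive group by a lattice, or the mapping torus of the matrix $B$. The algebras $\g(\delta)$ are at most $3$-step nilpotent. An isomorphism between lattices extends to the simply connected nilpotent groups that contain them \cite[Chapter II]{Rag}, so it is induced by a diffeomorphism. In the second case, an isomorphism between subgroups of finite index conjugates the corresponding monodromies over $\Z$, up to inversion. So the corresponding mapping tori are diffeomorphic. The converse is clear.
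\end{proof}

\end{document}
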